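\documentclass[a4paper,oneside,reqno]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm,booktabs,geometry,hyperref}

\newtheorem{theorem}[subsubsection]{Theorem}
\newtheorem{lemma}[subsubsection]{Lemma}
\newtheorem{corollary}[subsubsection]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[subsubsection]{Definition}
\newtheorem{construction}[subsubsection]{Construction}
\theoremstyle{remark}
\newtheorem{remark}[subsubsection]{Remark}

\newcommand{\A}{\mathbb A}
\newcommand{\G}{\mathbb G}
\newcommand{\PP}{\mathbb P}
\newcommand{\TT}{\mathbb T}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cH}{\mathcal H}
\newcommand{\cM}{\mathcal M}
\newcommand{\cO}{\mathcal O}
\newcommand{\DM}{\mathbf{DM}}
\newcommand{\eff}{\mathrm{eff}}
\newcommand{\an}{\mathrm{an}}
\newcommand{\Nis}{\mathrm{Nis}}
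\newcommand{\Sm}{\mathrm{Sm}}
\newcommand{\Alg}{\mathrm{Alg}}
\newcommand{\An}{\mathrm{An}}
\newcommand{\M}{\mathrm M}
\newcommand{\tw}[1]{\langle #1\rangle}
\newcommand{\wt}{\widetilde}
\DeclareMathOperator{\Cor}{Cor}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Map}{Map}
\DeclareMathOperator{\Tot}{Tot}
\DeclareMathOperator{\cone}{cone}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\CH}{CH}

\begin{document}

\title[A stable range for cancellation]{A stable range for cancellation in
cohomological correspondence categories}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{14F42, 14G22, 19E15}
\keywords{Correspondences, motives, cancellation, Berkovich spaces}

\begin{abstract}
We prove that over a smooth base of dimension $d\ge1$, the effective motives of any
cohomological correspondence category satisfy cancellation after $d-1$ Tate twists.
The ground field is arbitrary and no prime is inverted. For Voevodsky's motives the
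bound $d-1$ is optimal over every smooth base.
\end{abstract}
\maketitle

\section{Introduction}

Voevodsky's cancellation theorem \cite{Vo} says that the Tate twist is fully faithful on
effective motives over a perfect field. Morphisms in the stable category of motives can
therefore be computed from finite correspondences, without passing to a limit over all
twists. The theorem has since been proved for
\begin{itemize}
\item framed correspondences \cite{AGP};
\item Milnor--Witt and Grothendieck--Witt correspondences \cite{FO,Dr1}; and
\item finite flat correspondences \cite{Ba}.
\end{itemize}
Druzhinin and Kolderup \cite{DK} treated at once all correspondence categories $\Cor^A_k$
that come from a good cohomology theory $A^*$, for instance from an $\mathrm{MSL}$-algebra.
They proved strict homotopy invariance and cancellation, and deduced that
$\DM_A^\eff(k)\to\DM_A(k)$ is fully faithful if $k$ is infinite, perfect and of
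characteristic not $2$.

Their correspondences are defined over any smooth $k$-scheme $S$. However, the passage from
correspondences to motives rests on strict homotopy invariance, and this fails over bases of
positive dimension \cite{DKO1}. In this paper we determine how much of the cancellation
theorem survives. Write $\DM_A^\eff(S)(n)$ for the localizing subcategory generated by the
$n$-fold twists of effective motives.

\begin{theorem}\label{thm:main}
Let $k$ be any field, $A^*$ a good cohomology theory over $k$, and $S$ a smooth $k$-scheme
of dimension $d$.
\begin{itemize}
\item[(a)] If $n\ge\max(d-1,0)$, then for all $M,N\in\DM_A^\eff(S)$ the twist
\[
\Map(M,N(n))\to\Map(M(1),N(n+1))
\]
is an equivalence. Hence $\Sigma^\infty\colon\DM_A^\eff(S)(n)\to\DM_A(S)$ is fully faithful.
\item[(b)] If $A^*=\CH^*$ and $0\le n\le d-2$, then neither the twist nor $\Sigma^\infty$ is
fully faithful on $\DM_A^\eff(S)(n)$.
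\end{itemize}
\end{theorem}

For $d=0$ this is the embedding theorem of \cite{DK} without its hypotheses on $k$. For
$d\ge1$ it gives
\[
\Map_{\DM_A(S)}(\Sigma^\infty M,\Sigma^\infty N)\simeq
\Map_{\DM^\eff_A(S)}(M(d-1),N(d-1))
\]
for all effective $M$ and $N$, and no smaller twist works in general.

The number $d-1$ arises as follows. The boundary of an open subset $\{t\ne0\}$ of $S$ is a
Berkovich space of dimension $d-1$. On Berkovich spaces, strict homotopy invariance holds
over any base. We show that algebraic and analytic cohomology agree on a space of dimension
$n$ if the coefficients have been twisted $n$ times, because every class can then be moved
to have zero-dimensional support.

\subsection{Outline}
Section \ref{sec:motives} recalls what we need from \cite{DK}, and Section \ref{sec:nbhd}
evaluates presheaves on compact subsets of Berkovich spaces. Sections \ref{sec:shi} and
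\ref{sec:inj} prove analytic strict homotopy invariance and an injectivity theorem.
Section \ref{sec:comp} contains the comparison theorem, which is the main step. We prove
Theorem \ref{thm:main}(a) in Section \ref{sec:cancel} and Theorem \ref{thm:main}(b) in
Section \ref{sec:sharp}. Appendix \ref{app} contains two general position lemmas.

\subsection{Relationship to other works}
Voevodsky \cite{Vo} proves cancellation over any noetherian base for presheaves, that is,
before Nisnevich localization. Druzhinin \cite{Dr2} gives a proof of strict homotopy
invariance over imperfect fields, from which the case $d=0$ follows, so we do not claim
that case as new. See also \cite{Ga}, where the characteristic is inverted. Over bases of
positive dimension, \cite{DKO1,DKO2} describe $\Omega^\infty\Sigma^\infty$ for framed
correspondences by a colimit over all twists. Our theorem says that the analogous colimit
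for $A$-correspondences is constant from the term $d-1$ on. We know of no earlier result of
this kind, and we do not use the results of these four papers.

Homotopy invariance and cancellation for analytic motives are due to Ayoub \cite{Ay15}, and
Scholze \cite{Sch} proves cancellation for Berkovich motives over any base.
Theorem \ref{thm:shi} and Lemma \ref{lm:ancancel} are variants of their results. The graphs
of power maps used in the lemma come from \cite{Vo}. The proof of Theorem \ref{thm:comp}
adapts the blowing up of faces of Bloch and Levine \cite{Bl,Le}, Tevelev's tropical
compactifications \cite{Te}, and Suslin's generic equidimensionality \cite{Su}.
Section \ref{sec:inj} follows Quillen \cite{Qu} and Gillet--Levine \cite{GL}. The example
in Section \ref{sec:sharp} is in the spirit of \cite{Ay06}.

\subsection{Conventions and notation}
Schemes are separated. An \emph{essentially smooth} scheme is one that is smooth and of
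finite type over a local ring of a smooth $k$-scheme. From now on $S$ is essentially smooth.
We extend $A^*$, and all presheaves, to limits of smooth schemes by taking colimits.
Complexes are unbounded, and $\Tot$ is formed with direct sums. We write $\Delta^\bullet$
for the algebraic simplices and $\mathrm C_*K=\Tot K(-\times\Delta^\bullet)$.

Every local ring of an essentially smooth scheme is the local ring at a closed point of a
smooth scheme over a purely transcendental extension of $k$. To see this, choose a
transcendence basis of the residue field from a system of \'etale coordinates.

\section{Cohomological correspondences over a base}\label{sec:motives}

\subsubsection{}We use the following properties of the additive symmetric monoidal category
$\Cor^A_S$ of \cite[\S3]{DK}.
\begin{itemize}
\item[(A1)] A correspondence from $X$ to $Y$ has a closed support in $X\times_SY$ which is
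finite over $X$. If the support lies over an open subset of $Y$, the correspondence factors
through that subset. For $X$ henselian local,
$\Cor^A_S(X,Y)=\bigoplus_y\Cor^A_S(X,Y_y^h)$ \cite[\S3.4]{DK}. As in \cite[\S10.1]{DK}, it
follows that Nisnevich localization commutes with forgetting transfers.
\item[(A2)] Let $\cC\to U$ be a smooth curve, $\mu$ a trivialization of $\omega_{\cC/U}$,
$f\in\cO(\cC)$, and $Z$ an open and closed part of $Z(f)$ which is finite over $U$. These
data define $\Div(f)^\mu_Z\in\Cor^A_U(U,\cC)$. The construction is additive in $Z$, and is
compatible with base change in $U$ and with passage to \'etale neighborhoods of $Z$. If $Z$
is a section along which $\mu=df$, it gives that section \cite[\S\S3.5, 4]{DK}.
\item[(A3)] Over a field, homotopy invariant presheaves with $A$-transfers have injective
restriction maps between nonempty open subsets of $\A^1$ \cite[\S5]{DK}. Moreover, the map
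\[
\Cor^A(\Delta^\bullet\times X,Y)\to
\Cor^A((\Delta^\bullet\times X)\wedge\G_m^{\wedge1},Y\wedge\G_m^{\wedge1})
\]
is a quasi-isomorphism \cite[\S9]{DK}.
\end{itemize}

\subsubsection{}We identify $\DM_A^\eff(S)$ with the $\infty$-category of complexes of
presheaves on $\Cor^A_S$ that are \emph{motivic}, i.e., that are homotopy invariant and
satisfy Nisnevich excision. The localization functor is $L=\mathrm C_*L_\Nis$, because
colimits of complexes preserve excision. We write $\Z_A(Y)$ for the Nisnevich sheaf
represented by $Y\in\Sm_S$, and $\M(Y)=L\Z_A(Y)$.

Put $N\tw n=N(n)[2n]$. The right adjoint $\Omega$ of $N\mapsto N\tw1$ sends $K$ to the fiber
of $K(-\times\PP^1)\to K(-\times\infty)$. It commutes with colimits, and with pullback along
smooth morphisms and localizations. Inverting the twist gives $\DM_A(S)$, and
$\Omega^\infty\Sigma^\infty N=\varinjlim_i\Omega^i(N\tw i)$.

\subsubsection{}\label{par:models}We need two models for the twist. Let $P_n$ be the summand
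of $\Z_A(Y\times(\PP^1)^n)$ cut out by the projectors $\mathrm{id}-\infty$. Then
$LP_n=\M(Y)\tw n$. For a section $v$ of $(\PP^1)^n_S$ over $S$, put
\[
P_n^v=\Z_A(Y\times(\PP^1)^n)\big/\Z_A\bigl(Y\times_S((\PP^1)_S^n\setminus v)\bigr).
\]
The map $LP_n\to LP_n^v$ is an equivalence. For $n=1$ this holds because the complement of
$v$ is an $\A^1$-bundle, and the general case follows by tensor products and
Mayer--Vietoris. By (A1), if a section over $V$ has support $T$, then its image in $P_n^v$
vanishes outside the image of $T\cap v$ in $V$.

\section{\'Etale neighborhoods of compact sets}\label{sec:nbhd}

\subsubsection{}Give $k$ the trivial absolute value. Let $X^\an$ be the Berkovich space of
$X$, and $\cH(x)$ the completed residue field of $x\in X^\an$. For $X$ essentially smooth,
$X^\an$ is a subspace of the space of a smooth model. Its compact subsets have finite
cohomological dimension \cite{Be90,Be93}, so their cohomology commutes with colimits of
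complexes and satisfies proper base change.

Let $X^\circ\subseteq X^\an$ be the compact set of points that have a center on $X$. For
$C\subseteq X^\an$ compact and $W\in\Sm_k$, let $C\times W$ be the set of points of
$(X\times W)^\an$ lying over $C$ and over $W^\circ$. Thus $C\times\A^1$ is the closed unit
disc over $C$.

If $V\to X$ is \'etale, the points of $V^\an$ with trivial extension of completed residue
fields form a sheaf on $X^\an$ \cite[Theorem 3.4.1]{Be93}. This extends to an exact functor
$F\mapsto F^\an$ on Nisnevich sheaves. The stalk of $F^\an$ at $x$ is $F(\Lambda_x)$. Here
$\Lambda_x$ is the henselian local ring, ind-\'etale over $X$, whose residue field
$\kappa_x$ is the separable closure of $k(x)$ in $\cH(x)$. The valued field $\kappa_x$ is
henselian. Each of its finite extensions therefore has a unique extension of the absolute
value, and is separably closed in its completion. In particular, $F\mapsto F^\an$ commutes
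with finite direct images.

\begin{definition}
Let $X\in\Sm_S$ and let $C\subseteq X^\an$ be compact. An \emph{\'etale neighborhood} of $C$
is an \'etale $X$-scheme $V$ with a section over $C$ of the above sheaf. For a complex of
additive presheaves $K$ on $\Sm_S$, put $K(C)=\varinjlim_VK(V)$ and
\[
\Alg_K(C)=\Tot K(C\times\Delta^\bullet),\qquad
\An_K(C)=\Tot R\Gamma(C\times\Delta^\bullet,K^\an).
\]
\end{definition}

There is a natural map $\Alg_K\to\An_K$. Both sides commute with colimits in $K$ and take
finite disjoint unions to sums. Both are \emph{continuous}: they take cofiltered
intersections of compact sets to colimits.

\begin{lemma}\label{lm:formal}
The functors $\Alg_K$ and $\An_K$ invert $C\times\A^1\to C$. Both are unchanged if $K$ is
replaced by $\mathrm C_*K$, and $\An_K\simeq\An_{LK}$.
\end{lemma}

\begin{proof}
The usual subdivision of $\Delta^q\times\A^1$ is defined over $k$, which gives the first
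claim. For any $F$, the two evaluations $\Alg_{F(-\times\A^1)}(C)\to\Alg_F(C)$ factor
through $\Alg_F(C\times\A^1)$, so they agree. Hence $\Alg$ inverts the $\A^1$-homotopy
equivalences $K\to K(-\times\Delta^q)$. The same argument applies to $\An$, which also
inverts Nisnevich local equivalences.
\end{proof}

\subsubsection{}\label{par:tube}Suppose that $X'\to X$ is \'etale and is an isomorphism over
a closed subset $Z$. By Hensel's lemma it induces a homeomorphism
\[
X'^\circ\setminus(X'\setminus Z)^\circ\to X^\circ\setminus(X\setminus Z)^\circ
\]
which preserves completed residue fields. Now fix $t\in\cO(S)$ and put
\[
\cM(X)=\{x\in X^\circ:|t(x)|=1/2\},\qquad\chi K(X)=\An_K(\cM(X)).
\]
Cohomology relative to a closed subset is cohomology with compact supports of the
complement. So $\chi K$ satisfies Nisnevich excision, and it is a motivic complex on $\Sm_S$.

\begin{lemma}\label{lm:hens}
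Let $X$ be affine and let $X^h$ be its henselization along $t=0$. Then
$K(\cM(X))=K(X^h[1/t])$.
\end{lemma}

\begin{proof}
We may assume that $X$ is of finite type over $k$. Let $B=\cO(X^h)$ and let $\widehat B$ be
its $t$-adic completion. Then $\cM(X)$ is the spectrum of the affinoid algebra
$\widehat B[1/t]$. Embed an \'etale $X$-scheme $V$ as an open subset of a finite $X$-scheme
$\overline V$. Sections of $V$ over $\cM(X)$ are the same as $\widehat B[1/t]$-points of $V$
over $X$. Such a point extends to a $\widehat B$-point of $\overline V$, since $\widehat B$
is regular. There are only finitely many of these, so by Artin approximation
\cite[Tag 0AH5]{St} they are all defined over $B$. Thus the \'etale neighborhoods of
$\cM(X)$ are exactly the \'etale $X$-schemes with a map from $X^h[1/t]$.
\end{proof}

\begin{construction}\label{con:tr}
Suppose that $K$ has $A$-transfers, and let $C\subseteq X^\an$ and $C'\subseteq X'^\an$ be
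compact. Take data as in (A2) over an \'etale neighborhood $U$ of $C$, and let $Z_C$ be the
part of $Z^\an$ over $C$. Let $g\colon\cC\to X'$ be an $S$-morphism with
$g(Z_C)\subseteq C'$.

The map $q\colon Z\to U$ is finite and flat. If $V'$ is an \'etale neighborhood of $C'$, then
the Weil restriction $V$ of $Z\times_{X'}V'$ along $q$ is an \'etale neighborhood of $C$.
Over $V$ the scheme $Z$ lifts to $\cC\times_{X'}V'$, so (A2) gives a correspondence from $V$
to $V'$. In the colimit we get a \emph{transfer} $K(C')\to K(C)$. In the same way, a
decomposition of $Z_C$ into open and closed subsets comes from a decomposition of $Z$ over
some \'etale neighborhood, so each part has its own transfer.

Applied to all compact subsets of $C$, the construction gives a map of complexes of sheaves
$q_*(g^{-1}K^\an|_{Z_C})\to K^\an|_C$. It commutes with products with $\Delta^\bullet$.
Using Godement resolutions we obtain transfers on $\Alg_K$, on $\An_K$, and on the cone of
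$\Alg_K\to\An_K$. They have the properties listed in (A2).
\end{construction}

\section{Analytic strict homotopy invariance}\label{sec:shi}

In this section $K$ is a complex of presheaves with $A$-transfers over $S$, and $\Phi$ is
$\Alg_K$ or $\An_K$.

\subsubsection{}\label{par:setup}Let $X\in\Sm_S$, let $\kappa\subseteq\cO(X)$ be a finitely
generated separable extension of $k$, and let $t\in\cO(X)$. Let $\eta\in(\A^1_\kappa)^\an$
be the point which is trivial on $\kappa$ and has $|t|=1/2$. Fix a compact set
$C_0\subseteq X^\an$ lying over $\eta$.

For $W\in\Sm_k$ we have a map $p\colon C_0\times W\to\eta\times W$. Let $G_\Phi(W)$ be the
derived global sections of the sheaf on $\eta\times W$ associated with
$O\mapsto\Phi(p^{-1}\overline O)$. By continuity, the stalk of this sheaf at $w$ is
$\Phi(p^{-1}w)$. In particular $G_\Phi(\Spec k)=\Phi(C_0)$.

\begin{theorem}\label{thm:shi}
The complex $G_\Phi$ on $\Sm_k$ is motivic.
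\end{theorem}

\subsubsection{}We deduce the theorem from a Mayer--Vietoris sequence on the relative disc.

\begin{lemma}\label{lm:mv}
Let $C\subseteq X^\an$ be compact, with $|t|=1/2$ on $C$. Let $a\in\cO(X)[y]$ be monic and
nonconstant, with coefficients bounded by $1$ on $C$. For $J\subseteq[0,\infty)$ compact,
let $C_J\subseteq(X\times\A^1)^\an$ be the set of points over $C$ with $|a|\in J$. Fix $i$
and put $F_J=H^i\Phi(C_J)$. Then for $0<r\le r'<1$ the sequence
\[
0\to F_{[0,1]}\to F_{[r,1]}\oplus F_{[0,r']}\to F_{[r,r']}\to0
\]
is exact.
\end{lemma}

\begin{proof}
Choose $r_0,\rho,\rho',r_1\in2^{\mathbb Q}$ with $r_0<r\le r'<\rho<1<\rho'<r_1$. By
continuity we can arrange that any given classes, and any given relations between them,
extend when the endpoints $r,r',1$ are replaced by $r_0,\rho,r_1$. Take sufficiently
divisible integers $e'\gg e\gg0$. Multiplying $a^e$ and $a^{e'}$ by powers of $t$ gives
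polynomials $\phi,\phi'$ with
\[
|\phi|=(|a|/\rho)^e,\qquad|\phi'|=(|a|/\rho')^{e'}.
\]
We apply Construction \ref{con:tr}, with $\mu=dy$, to the following polynomials in $y$.
They have invertible leading coefficients. The source variable $x$ and the homotopy
parameter $\lambda$ range over unit discs.
\begin{center}
\begin{tabular}{@{}llll@{}}\toprule
polynomial & all roots & roots if $|a(x)|\ge r$ & roots if $\lambda=1$\\\midrule
$f_1=y-x+\phi$ & $|a|\le\rho$ & $|a|\ge r_0$ & \\
$f_2=y-x+\lambda\phi+\phi'$ & $|a|\le r_1$ & $|a|\ge r_0$ & $|a|\notin(\rho,1]$\\
$f_3=(1-\lambda)(y-x)+\lambda+\phi'$ & $|a|\le r_1$ & & $|a|=\rho'$\\\bottomrule
\end{tabular}
\end{center}
In each excluded region one term dominates. For the lower bounds, note that $a$ is
$1$-Lipschitz on the unit disc, so $|a(x)|\ge r$ and $|a(y)|\le r_0$ force $|y-x|\ge r$.

If $|a(x)|\le r'$, then $y\mapsto x-\lambda\phi(y)$ is a contraction of $\{|a|\le r'\}$. So
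$y-x+\lambda\phi$ has exactly one root in this set. This root is simple and has distance
less than $r_0$ from $x$. Varying $\lambda$ shows that the transfer along this
\emph{distinguished root} of $f_1$ is the restriction map, both $F_{[0,\rho]}\to F_{[0,r']}$
and $F_{[r_0,\rho]}\to F_{[r,r']}$. The other roots give a map
$\tau'\colon F_{[r_0,\rho]}\to F_{[0,r']}$. Likewise, $y-x+\phi'$ has exactly one root in
the unit disc, and the transfer along it is the restriction map.

\emph{Injectivity.} Let $\beta\in F_{[0,r_1]}$ vanish in $F_{[r_0,r_1]}$. Compare the
transfers of $f_3$ at $\lambda=0$ and $\lambda=1$. All roots other than the distinguished
one have $|a|\in[1,r_1]$. Hence $\beta=0$ in $F_{[0,1]}$.

\emph{Surjectivity.} Let $\beta\in F_{[r_0,\rho]}$. The transfer $\tau$ of $f_1$ gives
$\tau\beta\in F_{[r,1]}$, and $\beta=\tau\beta-\tau'\beta$ in $F_{[r,r']}$.

\emph{Exactness in the middle.} Let $\beta_1\in F_{[r_0,r_1]}$ and $\beta_2\in F_{[0,\rho]}$
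agree in $F_{[r_0,\rho]}$. Apply the homotopy $f_2$ to $\beta_1$ over $C_{[r,1]}$. At
$\lambda=0$ we get $\beta_1$ plus a transfer of $\beta_1$ along roots with $|a|>1$. At
$\lambda=1$ we get another such transfer, plus the transfer of $\beta_2$ along the roots
with $|a|\le\rho$. These three transfers are defined over all of $C_{[0,1]}$. So $\beta_1$
comes from $F_{[0,1]}$, and we may assume that $\beta_1=0$. Now
$\tau\beta_2\in F_{[0,1]}$ restricts to $\beta_2$ in $F_{[0,r']}$ and to zero in
$F_{[r,1]}$. By injectivity it is zero, and therefore $\beta_2=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:shi}]
Nisnevich excision follows as in \ref{par:tube}, since the stalk $\Phi(p^{-1}w)$ does not
change on passing to an \'etale neighborhood of $w$.

For homotopy invariance, fix $w\in\eta\times W$. The fiber of $\eta\times W\times\A^1$ over
$w$ is the unit disc $D$ over $\cH(w)$. We omit $p^{-1}$ from the notation, and write
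$\Phi^+$ for our sheaf restricted to $D$. By proper base change and Lemma \ref{lm:formal},
it suffices to show that $\Phi(D)\simeq R\Gamma(D,\Phi^+)$.

Consider monic nonconstant polynomials whose coefficients lie in the local ring of
$\A^1_\kappa\times W$ below $w$ and are bounded by $1$ at $w$. Their absolute values
separate the points of $D$. For a finite nonempty set $\Pi$ of them, let $\Gamma_\Pi$ be the
image of $D$ in $[0,1]^\Pi$. Then $D=\varprojlim\Gamma_\Pi$. Evaluating $\Phi$ on preimages
and sheafifying gives a sheaf $\Phi_\Pi$ on $\Gamma_\Pi$. By continuity, $\Phi^+$ is the
colimit of their pullbacks.

Let $a$ be the product of the elements of $\Pi$. The image of a point in $\Gamma_\Pi$ is
determined by a nearest root of $a$ and the distance to it, and $|a|$ increases strictly
with that distance. So $|a|\colon\Gamma_\Pi\to[0,1]$ has finite fibers. Hence $\Gamma_\Pi$
has cohomological dimension at most one, and $R\Gamma(\Gamma_\Pi,\Phi_\Pi)$ is the
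cohomology of the sheaf on $[0,1]$ associated with $J\mapsto\Phi(|a|^{-1}J)$. This is the
colimit of the \v Cech complexes of the subdivisions of $[0,1]$ into closed intervals.

Lemma \ref{lm:mv}, for the pairs $(r,r)$ and $(r,r')$, gives Mayer--Vietoris for every cover
$[0,r']=[0,r]\cup[r,r']$ with $0<r<r'\le1$. So each \v Cech complex is quasi-isomorphic to
$\Phi(D)$. Taking the colimit over $\Pi$ finishes the proof.
\end{proof}

\section{Injectivity for henselian local schemes}\label{sec:inj}

In this section $F$ is a homotopy invariant presheaf on $\Sm_S$ which has transfers for the
data in (A2), with the properties listed there.

\begin{theorem}\label{thm:inj}
Let $x\in X\in\Sm_S$, and let $\xi$ be the generic point of the component through $x$ of the
fiber of $X\to S$. If $\alpha\in F(X)$ vanishes on a Zariski neighborhood of $\xi$, then it
vanishes on $X^h_x$.
\end{theorem}

\subsubsection{}The theorem follows from a moving lemma for sections.

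\begin{lemma}\label{lm:section}
Let $U$ be affine, and either essentially smooth or the henselization of such a scheme at a
point. Let $g\colon\cC\to\A^1_U$ be \'etale, and suppose that $\Delta=Z(g)$ is a section of
$\cC\to U$. Then $\Delta$ is homotopic over $U$, by a correspondence as in \textup{(A2)}, to
a difference of such correspondences whose supports do not meet $\Delta$.
\end{lemma}

\begin{proof}
We first shrink $\cC$, using the contraction argument of \cite[\S6.7]{BLR}. Embed $\cC$ as
an open subset of a finite $\PP^1_U$-scheme $\overline\cC$. The maps
$H^1(\overline\cC,\cO((j-1)\Delta))\to H^1(\overline\cC,\cO(j\Delta))$ are surjections of
noetherian modules, so they are bijective for large $j$. Thus some section of
$\cO(j\Delta)$ generates it along $\Delta$. This section is a morphism
$\psi\colon\overline\cC\to\PP^1_U$ with polar divisor $j\Delta$.

The closed set $\psi(\overline\cC\setminus\cC)$ misses infinity, so it lies in the zero
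locus of a nonconstant monic polynomial $q$. Put $\tau=1/q(\psi)$ and
$\cC'=\tau^{-1}(\A^1_U)$. Then $\Delta\subseteq\cC'\subseteq\cC$ and $\tau\in(g)$. The map
$\tau\colon\cC'\to\A^1_U$ is proper and quasi-affine, hence finite.

Now put $h=\tau^\ell+(1-\lambda)g+\lambda$ on $\cC'\times\A^1$, with $\ell\gg0$. The function
$(1-\lambda)g+\lambda$ is integral over $\cO(U)[\lambda,\tau]$. Substituting $-\tau^\ell$ in
its equation shows that $\tau$ is integral over $\cO(U)[\lambda]$ on $Z(h)$. So $Z(h)$ is
finite over $U\times\A^1$. At $\lambda=0$ we have $Z(h)=\Delta\amalg Z'$ and $dh=dg$ along
$\Delta$. At $\lambda=1$ the zero locus misses $\Delta$. The required homotopy is
$\Div(h)^{dg}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:inj}]
We may assume that $X$ is affine, that the fiber through $x$ is irreducible of dimension
$e$, and that $\alpha$ vanishes outside a principal divisor $Z$ with $\xi\notin Z$ and
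$x\in Z$. By \cite[\S7, Lemma 5.12]{Qu}, the fiber has a map to $\A^{e-1}$ which is smooth
at $x$ and finite on $Z$. After shrinking $X$ around $x$, it lifts to a smooth map
$X\to\A^{e-1}_S$.

Put $U=X^h_x$ and $\cC=U\times_{\A^{e-1}_S}X$, with its diagonal section $\Delta$. The
preimage $\mathcal Z$ of $Z$ has finite closed fiber. Since $U$ is henselian, we can shrink
$\cC$ around $\Delta$ so that $\mathcal Z$ is local and finite over $U$, and $\Delta$ is cut
out by an \'etale map to $\A^1_U$. A closed subscheme that misses $\Delta$ then misses
$\mathcal Z$. Now apply Lemma \ref{lm:section}.
\end{proof}

\section{The comparison theorem}\label{sec:comp}

In this section we compare algebraic and analytic cohomology. The bound on the dimension
enters the proof of cancellation through this comparison.

\begin{theorem}\label{thm:comp}
In the situation of \ref{par:setup}, suppose that $X$ is affine and smooth over $\kappa$, of
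dimension at most $n+1$. Let $K=\M(Y)\tw n$ with $Y\in\Sm_X$. Then
$\Alg_K(C_0)\to\An_K(C_0)$ is a quasi-isomorphism.
\end{theorem}

\subsubsection{}Put $X'=X\otimes_{\kappa[t]}\kappa(t)$, which has dimension at most $n$. For
$W\in\Sm_k$, a Nisnevich sheaf $\cA$ on $X\times W$, and a compact set
$C\subseteq C_0\times W$, put
\[
H_\cA(C)=\cone\Bigl(\varinjlim_VR\Gamma_\Nis(V,\cA)\to R\Gamma(C,\cA^\an)\Bigr),
\]
where $V$ runs over the \'etale neighborhoods of $C$. We abbreviate $H_\cA(C_0\times W)$ to
$H_\cA(W)$. We first treat sheaves with zero-dimensional support.

\begin{lemma}\label{lm:qf}
Suppose that $\cA|_{X'\times W}$ vanishes outside a closed subset $T$ which is quasi-finite
over $W_{\kappa(t)}$. Then $H_\cA(p^{-1}w)=0$ for all $w\in\eta\times W$.
\end{lemma}

\begin{proof}
We may pass to the limit over the \'etale neighborhoods of $w$, and so work over
$\Lambda_w$. The points of $T^\an$ over $w$ correspond to the points of $T_{\kappa_w}$.
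Write $T_{\Lambda_w}=T_1\amalg T_2$, where $T_1$ is the union of the finite local components
whose closed points lie in $p^{-1}w$.

An \'etale neighborhood $V$ of $p^{-1}w$ comes with an $\cH(z)$-point over each closed point
$z$ of $T_1$. This point is defined over $\kappa_w(z)$, so it extends to a section of $V$
over $T_1$. After deleting the rest of the preimage of $T$, we still have a neighborhood.
Hence the first term of the cone is $R\Gamma(T_1,\cA)=\bigoplus_z\cA(\Lambda_z)$. The second
term is the same, since $\cA^\an|_{p^{-1}w}$ is supported at the points $z$.
\end{proof}

\subsubsection{}\label{par:rel}Let $D=\bigcup D_i$ be a strict normal crossing divisor in
$W$. For a presheaf of complexes $H$, let $H(W,D)$ be the total complex of
$H(W)\to\bigoplus H(D_i)\to\bigoplus H(D_i\cap D_j)\to\cdots$. We need two facts about it.

First, $H(\Delta^m,\partial\Delta^m)[m]$ is the $m$-skeleton of $\Tot H(\Delta^\bullet)$
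\cite[Lemma 1.2.4.17]{Lu}. If $H$ is homotopy invariant, it is therefore $H(\Spec k)$.

Second, let $\wt W$ be the blow-up of an intersection $Z$ of components of $D$, and let
$\wt D$ be the reduced preimage of $D$. Adding $Z$ to the list of the $D_i$ does not change
$H(W,D)$, because $Z$ lies in one of them. This gives a natural map
$H(W,D)\to H(\wt W,\wt D)$. Its cone is built from the blow-up squares of the strata of
$(W,D)$. So it is a quasi-isomorphism if $H$ is motivic \cite[\S3, Remark 2.30]{MV}.

\begin{proof}[Proof of Theorem \ref{thm:comp}]
Let $G=\cone(G_{\Alg_K}\to G_{\An_K})$. It is motivic by Theorem \ref{thm:shi}, and we must
show that $G(\Spec k)=0$. Write $P=P_n$. By Lemma \ref{lm:formal} we have
$G(\Spec k)=\Tot H_P(\Delta^\bullet)$. By \ref{par:rel}, it suffices to show that every
cohomology class $\alpha$ of $H_P(\Delta^m,\partial\Delta^m)$ vanishes in
$G(\Delta^m,\partial\Delta^m)$.

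Regard $\Delta^m$ as the open subset $\sum x_i\ne0$ of the toric variety $\PP^m$, with torus
$\TT=\G_m^m$. As in Appendix \ref{app}, call a subset of $X'\times\PP^m$ \emph{small} if its
part over each orbit $O$ has dimension at most $\dim O$.

\emph{Step 1: making the support small.} Cohomology commutes with filtered colimits. So
$\alpha$ comes from the subsheaves of $P$ generated by the pullbacks of finitely many
correspondences $\alpha_i\in P(V_i)$, where $V_i$ is \'etale over the product of $X$ with a
face. Let $T_i$ be the support of $\alpha_i$. For each face $F$, the part of $T_i$ over
$X'\times F$ has dimension at most $n+\dim F$. Its fiber over a general point
$v\in(\PP^1)^n_{\kappa(t)}$ therefore has dimension at most $\dim F$.

Choose $v\in\kappa[t]^n$ general for all $i$ and $F$. Let $Z\subseteq X'\times\Delta^m$ be
the union of the images of the sets $T_i\cap v$. It is constructible and small. The map
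$P\to K$ factors through $P^v=P_n^v$ by \ref{par:models}. Replace $\alpha$ by its image in
$H_{P^v}(\Delta^m,\partial\Delta^m)$. It now comes from the subsheaves of those sections
whose germs vanish at all points over $(X'\times\Delta^m)\setminus Z$.

\emph{Step 2: making the support closed.} By Lemma \ref{lm:toric} there is a sequence of
toric blow-ups $b\colon\wt\PP\to\PP^m$ such that the closure $T$ of $b^{-1}Z$ is small. Let
$\wt W=b^{-1}\Delta^m$, and let $\wt D$ be its intersection with the toric boundary. By
\ref{par:rel}, it suffices to show that $b^*\alpha$ vanishes in $G(\wt W,\wt D)$. This class
comes from the subsheaves of sections of $P^v$ with support in $T$.

\emph{Step 3: making the support quasi-finite.} Embed $X$ in an affine space over $\kappa$.
Consider the tuples $g=(1+t^\ell h_1,\dots,1+t^\ell h_m)$, where the $h_i$ are polynomials
of degree at most $m$ in the coordinates, with coefficients in $\kappa[t]$. Fix $\ell$ so
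large that all of them satisfy $|g_i-1|<1$ on $C_0$. They are Zariski dense among all tuples
of degree at most $m$ over $\kappa(t)$. By Lemma \ref{lm:translate} we can choose $g$ such
that $\gamma^{-1}T$ is quasi-finite over $\wt\PP_{\kappa(t)}$, where
\[
\gamma(x,w)=(x,g(x)w).
\]
We shrink $X$ around $C_0$ so that $g$ takes values in $\TT$.

Translation by $1+\lambda(g-1)$ is a morphism over $X$, defined on a Zariski neighborhood of
$C_0\times\wt\PP\times\A^1$. It preserves the orbit closures. Since $|g_i-1|<1$, it does not
move the centers of points on $\wt\PP$. It therefore maps $C_0\times W'\times\A^1$ into
$C_0\times W'$ for each stratum $W'$ of $(\wt W,\wt D)$. Thus $\gamma$ acts on
$H_{P^v}(\wt W,\wt D)$, and since $G$ is homotopy invariant, $b^*\alpha$ and
$\gamma^*b^*\alpha$ have the same image in $G(\wt W,\wt D)$.

The class $\gamma^*b^*\alpha$ comes from $H_\cA(\wt W,\wt D)$, where $\cA$ consists, on each
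stratum, of the sections of $P^v$ with support in $\gamma^{-1}T$. The map $H_\cA(W')\to G(W')$
factors, naturally in $W'$, through the cohomology of the sheaf on $\eta\times W'$ with
stalks $H_\cA(p^{-1}w)$. These stalks vanish by Lemma \ref{lm:qf}. So the image of the class
is zero.
\end{proof}

\subsubsection{}\label{par:boundary}We now translate the theorem into a statement about
motives. Let $t\in\cO(S)$, let $Y$ be smooth over $S[1/t]$, and let $K=\M(Y)\tw n$, viewed
over $S$. Forget the transfers, and put
\[
j_*K(X)=K(X[1/t]),\qquad\partial K=\cone(K\to j_*K).
\]
By (A1), $P_n$ vanishes on every henselian local scheme on which $t$ is not invertible. So
$P_n$ is extended by zero from $S[1/t]$. Consequently, the mapping complex from $K$ to any
motivic complex that vanishes over $S[1/t]$ is zero. In particular, the natural map
$j_*K\to\chi K$ factors uniquely through $\partial K$.

\begin{corollary}\label{cor:nearby}
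If $\dim S\le n+1$, then $\partial K\to\chi K$ is an equivalence.
\end{corollary}

\begin{proof}
For a complex $F$ and affine $X$, put $F^h(X)=F(X^h)$. The functor $F\mapsto LF^h$ inverts
Nisnevich local equivalences, as one sees on stalks. It inverts $F\to\mathrm C_*F$ by the
argument of Lemma \ref{lm:formal}. Hence $LK^h=LP_n^h=0$. By excision and
Lemma \ref{lm:hens}, $\partial K(X)$ is the cone of $K^h(X)\to K(\cM(X))$. It follows that
$\partial K\simeq L\Alg_K(\cM(-))$.

It remains to show that $Q(X)=\cone(\Alg_K(\cM(X))\to\An_K(\cM(X)))$ is Nisnevich locally
zero. Its cohomology presheaves are homotopy invariant, and they have the transfers of
Construction \ref{con:tr}. By Theorem \ref{thm:inj}, it suffices to show that $Q$ vanishes
on $\Spec\cO_{X,\xi}$ when $\xi$ is a generic point of a fiber of $X\to S$. This ring has
dimension at most $n+1$. So it is a local ring of a smooth affine scheme of dimension at
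most $n+1$ over some field $\kappa$. Spread out $Y$, and apply Theorem \ref{thm:comp} with
$C_0=\cM(\Spec\cO_{X,\xi})$.
\end{proof}

\section{The cancellation theorem}\label{sec:cancel}

In this section we prove the following statement. It implies Theorem \ref{thm:main}(a),
since $\Omega$ commutes with colimits and
$\Omega^\infty\Sigma^\infty N=\varinjlim\Omega^i(N\tw i)$.

\begin{theorem}\label{thm:cancel}
Let $S$ be essentially smooth, $Y\in\Sm_S$, and $n\ge\max(\dim S-1,0)$. Put $K=\M(Y)\tw n$
and $K'=K\tw1$. Then $K\to\Omega K'$ is an equivalence.
\end{theorem}

\subsubsection{}We begin with the case of a field.

\begin{lemma}\label{lm:field}
Theorem \ref{thm:cancel} holds if $S=\Spec\kappa$ is the spectrum of a field.
\end{lemma}

\begin{proof}
Let $F$ be a homotopy invariant complex with $A$-transfers over $\kappa$ such that $LF=0$.
We claim that $F(\kappa)=0$. Apply Theorem \ref{thm:shi} with $X=\A^1_\kappa$ and
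$C_0=\{\eta\}$. It shows that the composite
\[
\Alg_F(\eta)\to\An_F(\eta)\to\Tot G_{\Alg_F}(\Delta^\bullet)
\]
is a quasi-isomorphism. The middle term is zero, so $\Alg_F(\eta)=0$.

Now take a class of $F(\kappa)$. By Lemma \ref{lm:hens} and \ref{par:rel}, there are an
integer $m$ and an \'etale neighborhood $V$ of $0\times\Delta^m_\kappa$ in
$\A^1\times\Delta^m_\kappa$ such that the class is killed by
\[
F(\kappa)\simeq F(\Delta^m_\kappa,\partial\Delta^m_\kappa)[m]\to
F\bigl(V[1/t],V[1/t]|_{\partial\Delta^m}\bigr)[m].
\]
This map has a left inverse, given by Lemma \ref{lm:section} for $U=\Delta^m_\kappa$ and
$g=t$, together with its base changes to the faces. This proves the claim.

The claim applies equally over the function field $\kappa'$ of any smooth $\kappa$-scheme.
By the injectivity in (A3), $F$ also vanishes on $\G_{m,\kappa'}$. So for any presheaf $P$
with $A$-transfers, $\mathrm C_*P\to LP$ is a quasi-isomorphism on $\Spec\kappa'$ and on
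$\G_{m,\kappa'}$. By the second part of (A3), the cone of $\M(Y)\to\Omega(\M(Y)\tw1)$
vanishes on function fields. It is then zero by Theorem \ref{thm:inj}. The motives $\M(Y)$
generate, so the lemma follows.
\end{proof}

\subsubsection{}Next we pass from algebraic to analytic cancellation. The following lemma
needs no bound on the dimension.

\begin{lemma}\label{lm:ancancel}
Let $K=\M(Y)\tw n$ and $K'=K\tw1$, for any $n\ge0$. Suppose that $K\to\Omega K'$ is an
equivalence. Then for all $X\in\Sm_S$ and all compact $C\subseteq X^\an$, the map
\[
c\colon\An_{K'(-\times\PP^1)}(C)\to\An_{K'}(C\times\PP^1)
\]
is a quasi-isomorphism. Hence $\An_K(C)$ is the fiber of
$\An_{K'}(C\times\PP^1)\to\An_{K'}(C\times\infty)$.
\end{lemma}

\begin{proof}
Let $u$ be the coordinate on the source $\PP^1$. Put $P=P_{n+1}$, and let $v_\ell$ be the
section $u^\ell$ of the last factor $\PP^1$ of its target. Apply \ref{par:models} to that
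factor, over $S\times\PP^1$. We obtain a sheaf $Q_\ell$ and a factorization
$P\to Q_\ell\to K'$. The image in $Q_\ell$ of a section with support $T$ vanishes outside
the image of $T\cap v_\ell$.

For $W\in\Sm_S$, we define the following objects, all functorial in $W$.
\begin{itemize}
\item $P^{(\ell)}\subseteq P$ is the sheaf on $W\times\PP^1$ of sections which locally have
a support $T$ such that $T\cap v_{\ell'}$ is quasi-finite over $W$ for all $\ell'\ge\ell$.
\item $\cA\subseteq Q_\ell$ is the sheaf on $W\times\PP^1$ of sections which locally vanish
outside a closed set quasi-finite over $W$. It contains the image of $P^{(\ell)}$.
\item $\cB(W)$ is the group of sections of $Q_\ell$ on $W\times\PP^1$ which vanish outside a
closed set finite over $W$.
\end{itemize}

A support $T$ is quasi-finite over $W\times\PP^1$. By noetherian induction on $W$, the
images of its fibers in $\PP^1\times\PP^1$ lie in curves of bounded bidegree. They therefore
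meet $v_\ell$ in finite sets for all large $\ell$. Thus $P=\bigcup P^{(\ell)}$, and the maps
$\iota_\ell\colon\An_{P^{(\ell)}}(C\times\PP^1)\to\An_{K'}(C\times\PP^1)$ become a
quasi-isomorphism in the colimit.

Let $w\in W^\an$. On the fiber $\PP^{1,\an}_{\cH(w)}$, the sheaf $\cA^\an$ is a direct sum
of skyscraper sheaves at the closed points $z$ of $\PP^1_{\kappa_w}$. Its cohomology is
$\bigoplus_z\cA(\Lambda_z)$, in degree zero. Here $\Lambda_z$ is the henselization of
$\PP^1_{\Lambda_w}$ at $z$. A closed subscheme of $\Spec\Lambda_z$ with finite closed fiber
is finite over $\Lambda_w$, and it embeds in $\PP^1_{\Lambda_w}$. So by excision the sum
equals $\cB(\Lambda_w)$. Proper base change gives $\An_\cB(C)\simeq\An_\cA(C\times\PP^1)$.
We obtain a map
\[
\rho_\ell\colon\An_{P^{(\ell)}}(C\times\PP^1)\to\An_\cA(C\times\PP^1)\simeq\An_\cB(C)
\to\An_{K'(-\times\PP^1)}(C)
\]
with $c\rho_\ell=\iota_\ell$. Hence $c$ is surjective on cohomology.

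Finally, consider the map $P_n\oplus P\to P(-\times\PP^1)$ given by the product with
$\mathrm{id}-\infty$ on the first summand, and by pullback on the second. By hypothesis it
induces an equivalence $L(P_n\oplus P)\simeq K'(-\times\PP^1)$. For $\ell\ge2$, the supports
of the sections in its image meet $v_\ell$ in sets finite over $W$. So it induces compatible
maps
\[
\theta_\ell\colon\An_{K'(-\times\PP^1)}(C)\to\An_{P^{(\ell)}}(C\times\PP^1)
\]
with $\rho_\ell\theta_\ell=\mathrm{id}$ and $\iota_\ell\theta_\ell=c$. Thus $c$ is a
filtered colimit of split injections on cohomology, and is injective.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:cancel}]
We use induction on $d=\dim S$, starting from Lemma \ref{lm:field}. The assertion can be
checked on henselian local schemes. We may therefore assume that $S$ is local with closed
point $s$, and we may replace $S$ by an \'etale neighborhood of $s$. So we may assume that
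$S$ is essentially smooth over a field $\kappa$, separable over $k$, such that $k(s)/\kappa$
is finite and purely inseparable.

The motives $N$ such that $N\tw n\to\Omega(N\tw{n+1})$ is an equivalence form a localizing
subcategory. By Lemma \ref{lm:field} it contains $\M(Y_0\times_\kappa S)$ for all
$Y_0\in\Sm_\kappa$.

It also contains $\M(Y)$ if $Y$ is smooth over $S[1/t]$ for some $t\in\mathfrak m_s$. Indeed,
$K\to\Omega K'$ is an equivalence over $S[1/t]$ by induction. Hence $j_*K\simeq\Omega j_*K'$,
and $\chi K\simeq\Omega\chi K'$ by Lemma \ref{lm:ancancel}. By Corollary \ref{cor:nearby}
and the uniqueness in \ref{par:boundary}, the map $\partial K\to\Omega\partial K'$ is an
equivalence. So $K\to\Omega K'$ is an equivalence. By Mayer--Vietoris, the subcategory then
contains $\M(Y)$ whenever $Y_s=\varnothing$.

It remains to treat schemes $Y$ that are \'etale over some $\A^e_S$, since their motives
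generate. The \'etale site is invariant under purely inseparable extensions, so
$Y_s\cong Y_0\otimes_\kappa k(s)$ for some $Y_0$ \'etale over $\A^e_\kappa$. Remove from
$Y\times_{\A^e_S}(Y_0\times_\kappa S)$ the complement of the diagonal in the closed fiber.
The result is a common \'etale neighborhood of $Y_s$ in $Y$ and in $Y_0\times_\kappa S$. By
excision, $\M(Y)$ and $\M(Y_0\times_\kappa S)$ agree modulo motives of schemes with empty
closed fiber. This finishes the proof.
\end{proof}

\section{Optimality of the bound}\label{sec:sharp}

In this section we prove Theorem \ref{thm:main}(b). Thus $A^*=\CH^*$, and $S$ is smooth over
$k$ of dimension $d\ge2$. The obstruction is a $(d-1)$-sphere in the Berkovich space of a
double cover. Choose a closed point $s$ on a component of dimension $d$, with $k(s)/k$
separable. We may shrink $S$ to an affine neighborhood of $s$ on which a regular system of
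parameters $x_1,\dots,x_d$ is defined.

\begin{lemma}\label{lm:sphere}
There are a function $t\in\cO(S)$, a finite \'etale map $f\colon Y\to S[1/t]$, and a compact
set $\Sigma\subseteq\cM(S)$ of points centered at $s$, such that
$H^{d-1}(\Sigma,f_*\Z)\ne0$.
\end{lemma}

\begin{proof}
Fix an odd integer $\ell>2d$. Put $p=x_1\cdots x_d$, $q=\sum x_i^\ell$ and $t=p^2-4q$.
Define $Y$ by $z^2-pz+q=0$. Let $\Sigma$ consist of the monomial valuations on
$k(s)[[x_1,\dots,x_d]]$ whose weights $w_i>0$ satisfy
\[
2\textstyle\sum_jw_j\le\ell\min_iw_i,
\]
scaled so that $|t|=1/2$. This set is homeomorphic to a closed $(d-1)$-simplex.

In the interior of $\Sigma$ we have $|q|<|p|^2$, so the cover splits by Hensel's lemma. On
the boundary, the initial form of the equation is $z^2-pz+q_I$, where
$q_I=\sum_{i\in I}x_i^\ell$ and $I\ne\varnothing$. This polynomial is irreducible over
$k(s)(x_1,\dots,x_d)$. Otherwise its roots would be homogeneous polynomials whose degrees
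add up to the odd number $\ell$, and their sum $p$ could not be homogeneous. So each
boundary point has exactly one preimage. The preimage of $\Sigma$ thus consists of two
simplices glued along their boundary.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}\textup{(b)}]
The subcategories decrease with $n$, and full faithfulness of $\Sigma^\infty$ on one of them
implies that of the twist. So it suffices to take $n=d-2$ and to derive a contradiction from
full faithfulness of the twist.

Take $t$, $Y$ and $\Sigma$ as in Lemma \ref{lm:sphere}, and put $K_r=\M(Y)\tw r$. Since $f$
is finite \'etale,
\[
j_*K_r(X)=R\Gamma_\Nis(X\times_SY,\Z(r)[2r]).
\]
These complexes have no cohomology in positive degrees \cite[Theorem 19.3]{MVW}. By
Lemma \ref{lm:field}, the maps $K_r\to\Omega K_{r+1}$ are equivalences over $S[1/t]$.

Our assumption gives $\Omega^nK_n\simeq\Omega^{n+1}K_{n+1}$. Together with
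Corollary \ref{cor:nearby} and Lemma \ref{lm:ancancel}, this shows that the natural map
$\Omega^n\partial K_n\to\Omega^n\chi K_n$ is an equivalence:
\[
\Omega^n\partial K_n\simeq\Omega^{n+1}\partial K_{n+1}\simeq
\Omega^{n+1}\chi K_{n+1}\simeq\Omega^n\chi K_n .
\]

For $X\in\Sm_S$ let $\Sigma_X$ be the preimage of $\Sigma$ in $\cM(X)$, and put
$E(X)=\An_{K_n}(\Sigma_X)$. As in \ref{par:tube}, $E$ is motivic. It vanishes over
$S\setminus s$. By Lemma \ref{lm:ancancel} and the contractibility of polydiscs, the map
$\Omega^n\chi K_n(S)\to\Omega^nE(S)$ is the restriction
\[
R\Gamma(\cM(S),f_*\Z)\to R\Gamma(\Sigma,f_*\Z).
\]
It is surjective on $H^{d-1}$, because the affinoid space $\cM(S)$ has topological dimension
at most $d-1$ \cite[Theorem 3.2.6]{Be90}. Hence
$\Omega^n\partial K_n(S)\to\Omega^nE(S)$ is nonzero on $H^{d-1}$.

On the other hand, let $i\colon s\to S$ be the inclusion. For motivic complexes without
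transfers, the localization theorem says that a complex which vanishes over $S\setminus s$
is fixed by $i_*i^*$; see \cite[\S3, Theorem 2.21]{MV} and \cite[\S4.5.3]{Ay07}. So
$\partial K_n\to E$ factors through $i_*B$, where $B=i^*\partial K_n$. Since $K_n$ is
extended by zero, $B=i^*j_*K_n$. This is the motivic localization of a complex with no
cohomology in positive degrees. By Morel's connectivity theorem over the field $k(s)$
\cite{Mo,HK}, the cohomology sheaves of $B$ vanish in positive degrees. Now
$\Omega^ni_*B(S)$ is a summand of $B((\PP^1)^n_{k(s)})$, so it has no cohomology above
degree $n=d-2$. This is a contradiction.
\end{proof}

\begin{remark}
Part (b) shows that $d-1$ is the best bound valid for all good cohomology theories. We do
not determine the best bound for each individual theory.
\end{remark}

\appendix
\section{Geometric ingredients}\label{app}

In this appendix we work over an arbitrary field. Let $X'$ be an affine scheme of finite
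type, and let $\TT=\G_m^m$. If $W$ is a toric variety with torus $\TT$, a constructible
subset $Z\subseteq X'\times W$ is \emph{small} if $\dim(Z\cap(X'\times O))\le\dim O$ for
every orbit $O$.

\begin{lemma}\label{lm:toric}
Let $Z\subseteq X'\times\PP^m$ be small. Then there is a sequence $b\colon\wt\PP\to\PP^m$ of
blow-ups of orbit closures such that the closure of $b^{-1}Z$ is small.
\end{lemma}

\begin{proof}
Let $\overline X$ be a projective closure of $X'$. For each orbit $O$, let $Z_O$ be the
closure of $Z\cap(X'\times O)$ in $\overline X\times O$. Consider the schematic closure of
\[
\{(x,g,w)\in\overline X\times\TT\times O:(x,gw)\in Z_O\}
\]
in $\overline X\times\PP^m\times O$. It is stable under $h(x,g,w)=(x,gh^{-1},hw)$. It is
therefore flat over $O$, with fibers of dimension at most $m$. It defines an equivariant map
from $O$ to the Hilbert scheme of $\overline X\times\PP^m$. In an equivariant projective
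embedding, this map is given by finitely many characters $\chi_i$ of $\TT$.

By \cite{DP}, finitely many characters can be made into morphisms to $\PP^1$ by a sequence
of blow-ups of orbit closures. Choose $b$ to achieve this for all the ratios
$\chi_i/\chi_j$ and all $O$. Let $\wt O$ be an orbit of $\wt\PP$ over $O$, with closure $W$.
Locally on $W$, there is a $j$ such that all the ratios $\chi_i/\chi_j$ are regular. So the
map to the Hilbert scheme extends to $W$. We obtain a flat family over $W$, again with
fibers of dimension at most $m$.

Let $T$ be the closure in $\overline X\times W$ of the preimage of $Z_O$ in
$\overline X\times\wt O$. The set $\{(x,g,w):(x,gw)\in T\}\cong T\times\TT$ is the closure
in $\overline X\times\TT\times W$ of its part over $\wt O$. So it lies in the flat family.
Its fiber over a point of an orbit $O'\subseteq W$ has dimension
$\dim(T\cap(\overline X\times O'))+m-\dim O'$. This number is at most $m$, so $T$ is small.
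The closure of $b^{-1}Z$ lies in the union of finitely many such sets $T$.
\end{proof}

\begin{lemma}\label{lm:translate}
Let $T\subseteq X'\times W$ be closed and small. Fix an affine embedding of $X'$, and let
$\mathcal G$ be the space of $m$-tuples of polynomials of degree at most $m$. Then for
general $g\in\mathcal G$, the set
\[
\{(x,w)\in X'\times W:g(x)\in\TT,\ (x,g(x)w)\in T\}
\]
is quasi-finite over $W$.
\end{lemma}

\begin{proof}
We may assume that the field is algebraically closed, and we treat one orbit $O$ at a time.
Let $I$ be the variety of tuples $(g,w,x_0,\dots,x_m)$, where $w\in O$, the points
$x_i\in X'$ are distinct, $g(x_i)\in\TT$, and $(x_i,g(x_i)w)\in T$. Map $I$ to
$O\times(T\cap(X'\times O))^{m+1}$ by recording $w$ and the points $(x_i,g(x_i)w)$.

Polynomials of degree at most $m$ take arbitrary values at $m+1$ distinct points. So the
nonempty fibers of this map have codimension $(m+1)\dim O$ in $\mathcal G$. Since $T$ is
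small, $\dim I\le\dim\mathcal G+\dim O$.

Call $(g,w)$ bad if the set in the statement has infinite fiber over $w$. The fiber of $I$
over a bad pair has dimension at least $m+1$. So the bad pairs form a constructible set of
dimension at most $\dim\mathcal G+\dim O-m-1<\dim\mathcal G$. Its image in $\mathcal G$ is
not dense.
\end{proof}

\end{document}
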